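\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[mathscr]{euscript}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[textwidth=160mm,hcentering]{geometry}
\usepackage[colorlinks]{hyperref}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{cons}[theo]{Construction}
\theoremstyle{remark}
\newtheorem{exa}[theo]{Example}
\numberwithin{equation}{section}
\newcommand{\E}{\mathscr{E}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cat}{\mathbf}
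\newcommand{\on}{\mathrm}
\newcommand{\Map}{\on{Map}}
\newcommand{\Aut}{\on{Aut}}
\DeclareMathOperator*{\colim}{colim}

\title{Operads, spherical fibrations and field theories without framings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Horel showed that framed bordisms act on categories of modules over an $\E_d$-algebra. We extend this action, for the same algebras and without inverting any prime, to bordisms whose tangent bundle is pulled back from the $(d-2)$-skeleton of $G/O$. A $d$-manifold of homotopy dimension at most $d-2$ is of this kind exactly when its tangent sphere bundle is fiber homotopy trivial, and this condition is necessary. The main step is to show that, over a complex of dimension at most $d-2$, the little disks operad of a rank $d$ vector bundle depends only on its spherical fibration. At the prime $2$ we use a Galois symmetry obtained by writing $\R^3$ as the cone on the projective line.
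\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

To integrate an algebra over the little disks operad $\E_d$ on a manifold, one must first place the algebra in each tangent space. One can do this by framing the manifold, or by giving the algebra more structure, such as a compatible action of $SO(d)$. Horel \cite{Hor} takes the first route. Given an $\E_d$-algebra $A$, he attaches a category of $A$-modules to each $(d-1)$-manifold with a $d$-framing and a functor to each framed bordism. His main theorem assembles these into a map of operads. Our aim is to weaken the hypothesis on the manifolds while asking nothing more of $A$.

There is a limit to what can be hoped for. The binary operations in the little disks operad $\E_V$ of a vector space $V$ form the sphere of $V$. So if every $\E_d$-algebra can be placed on a manifold, its tangent sphere bundle is fiber homotopy trivial. This is much weaker than being parallelizable; for instance, it allows nonzero Pontryagin classes. We prove that in a range it is the only obstruction.

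Our first result concerns the operads themselves (see \ref{integral}). \emph{Let $V$ and $V'$ be vector bundles of rank $d$ over a finite complex of dimension at most $d-2$. The families of operads $\E_V$ and $\E_{V'}$ are equivalent if and only if $V$ and $V'$ are stably fiber homotopy equivalent.} The operads here are operads in spaces. They are not localized, linearized or truncated.

Our second result is the extension of Horel's theorem (see \ref{main}). Let $\theta_d$ be the tangential structure given by the $(d-2)$-skeleton of $G/O$. \emph{For every $\E_d$-algebra in a presentably symmetric monoidal $\infty$-category, the field theory on framed bordisms extends to $\theta_d$-bordisms.} On manifolds of homotopy dimension at most $d-2$ this hypothesis is the weakest possible (see \ref{optimal}). It follows that an $\E_{d+2}$-algebra gives a $d$-dimensional field theory in which every bordism with stably fiber homotopy trivial tangent bundle acts (see \ref{change}).

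The proof is modeled on Sullivan's proof of the Adams conjecture. Configurations in a complex vector space form algebraic varieties, so the Galois group acts on their completions. The difficulty is at the prime $2$. There, complex bundles account for only half of the kernel of the $J$-homomorphism on $\pi_{8j}BO$, and configurations in a real vector space have no evident algebraic model. We observe that $\R^3$, with its rotations, is the cone on $\PP^1(\C)$ with its Möbius transformations. This gives a Galois symmetry of the completion of $\E_3$ compatible with $SO(3)$, which supplies the missing half. We then glue the complex and the three-dimensional symmetries into a monoid with good homological stability. Finally, we assemble the primes using the rational homotopy groups of $\Aut(\E_d)$.

Two dimensions are lost in the argument, in \ref{correction}. We do not know whether the first result holds over complexes of dimension $d-1$ or $d$. So for an $\E_d$-algebra, as opposed to an $\E_{d+2}$-algebra, we do not reach every closed $d$-manifold with trivial tangent sphere bundle. We also make no uniqueness claim for the extension.

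\subsection*{Related work}

Scheimbauer \cite{Sch} extended the framed theory down to points. The algebras for which it extends to dimension $d+1$ were characterized in \cite{Bus} and \cite{SSS}. Krannich and Kupers \cite{KK1,KK2} constructed a functor from the bordism category itself to the Morita category of right modules, and we use their functor. In these works, a bare $\E_d$-algebra is integrated only over framed manifolds.

With real coefficients, Khoroshkin and Willwacher \cite{KW} showed that the action of $SO(d)$ on $\E_d$ involves only the Euler class or the top Pontryagin class. This is the closest earlier result to \ref{integral}; see also \cite{BCH,KK3} for rational statements. Boavida de Brito and Horel \cite{BH} made the Galois group act on the $p$-completion of $\E_d$ by letting it act on one factor of $\R^2\times\R^{d-2}$. We use that idea in \ref{correction}. An algebraic model for configuration categories of varieties, different from ours, is given in \cite{BHK}. The way we estimate stability comes from \cite{GKR}, and the use of planar bundles to generate real $K$-theory is due to Becker \cite{Bec}.

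\subsection*{Conventions}

\begin{itemize}
\item Categories and operads are $\infty$-categories and $\infty$-operads. For a bundle $V$ over $B$, the family $\E_V$ is the composite $B\to BO(d)\to B\Aut(\E_d)$.

\item $\V=\coprod BO(m)$ and $\V_\C=\coprod BU(n)$ are commutative monoids under direct sum.

\item In the first three sections, $p$ is any prime and $L$ denotes $p$-completion, applied objectwise to diagrams and operads. Chains $C_*$ and homology have coefficients in $\overline{\F}_p$. A chain complex is \emph{$j$-connective} if its homology vanishes below degree $j$.

\item $\cat{A}$ is the category of cocommutative coalgebras in chain complexes over $\overline{\F}_p$. It is presentable and its product is the tensor product. The functor $C_*$ from spaces to $\cat{A}$ preserves colimits and finite products. We write $U$ for its right adjoint.

\item A space $X$ is \emph{tame} if it is connected, $H_*(X)$ is of finite type and $H_1(X)=0$. Then $LX$ is simply connected, $X\to LX$ is a homology equivalence \cite[VII.3.2]{BK}, and $UC_*X\simeq LX$ by Mandell's theorem \cite{Man}.
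\end{itemize}

\section{Configuration objects}

In this section, we encode the operad $\E_V$ by the diagonal stratifications of the powers of $V$. This encoding also makes sense for varieties and for cones.

\subsection{Stratified spaces}

Let $P$ be a finite poset, whose upward closed subsets are declared open. A \emph{stratified space} is a locally closed semialgebraic set $Z$ with a continuous map to $P$ whose fibers $Z_a$ are semialgebraic. For $a_0\leq\dots\leq a_n$, consider the space of maps $\Delta^n\to Z$ which send a point into $Z_{a_j}$ when its last nonzero coordinate is the $j$-th. These spaces form a simplicial space $N(Z)$ over the nerve $NP$. The functor $N$ preserves finite products.

Call a simplicial space over $NP$ \emph{conservative} if its degeneracy maps are equivalences over each chain of $P$. The object $N(Z)$ is conservative. Let $\Lambda$ be the left adjoint to the inclusion of conservative objects. Let $T=\prod_a Ri_{a*}i_a^*$ be the monad on complexes of sheaves on $Z$ defined by the inclusions $i_a$ of the strata.

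\begin{prop}\label{strat}
Let $Z\to P$ be a stratified space.
\begin{enumerate}
\item If the stratification is coarsened along $P\to P'$, the new $N(Z)$ is obtained by applying $\Lambda$ to the old one, viewed over $NP'$.
\item There is a natural equivalence of cosimplicial commutative algebras
\[R\Gamma(Z,T^{\bullet+1}\F_p)\simeq C^*(N(Z)_\bullet;\F_p).\]
\end{enumerate}
\end{prop}

\begin{proof}
Choose a locally finite triangulation $Z=|K|$ for which the stratification comes from a simplicial map $K\to NP$. Let $\on{Sing}^PZ$ be the simplicial set of points of $N(Z)$. Douteau and Waas \cite{DW} prove that realization and the stratified singular set preserve homotopy links. In our notation, $\Lambda K\to\Lambda\on{Sing}^PZ\to N(Z)$ are equivalences. The same $K$ serves for $P'$, which gives (1).

The left side of (2) is natural for continuous stratified maps. It is conservative because each $Ri_{a*}i_a^*$ is idempotent. On a stratified simplex it is $\F_p$ over the chains contained in the image of the stratification and zero over the others. Restriction to singular simplices therefore gives a natural map from the left side to $C^*(\Lambda\on{Sing}^PZ;\F_p)$, which is an equivalence for simplices. Both sides turn attachments of simplices into pullbacks, so the map is an equivalence for $|K|$ by induction on skeleta.
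\end{proof}

\subsection{The monoidal category of configuration objects}

Let $P_k$ be the set of equivalence relations on $\{1,\dots,k\}$, ordered by reverse inclusion. It is contravariant in the finite set $k$, and it is a commutative monoid under intersection.

\begin{defi}
A \emph{configuration object} is a functor $F$ from $\cat{Fin}^{\on{op}}$ to simplicial spaces, with a map to $k\mapsto NP_k$, such that each $F(k)$ is conservative. Its \emph{base} is the space $F(\varnothing)$. We write $\cat{X}$ for the category of configuration objects and put
\[(F\boxtimes F')(k)=\Lambda\big(F(k)\times F'(k)\to NP_k\times NP_k\xrightarrow{\cap}NP_k\big).\]
\end{defi}

The localization $\Lambda$ is generated by degeneracies between simplices. These are stratum-preserving simplicial homotopy equivalences. Such equivalences are inverted by $\Lambda$ and are stable under products. Hence $\boxtimes$ makes $\cat{X}$ presentably symmetric monoidal. Moreover $\cat{X}$ is a presheaf category, so $\cat{X}_{\cat{A}}=\cat{X}\otimes\cat{A}$ consists of the same diagrams with values in $\cat{A}$. The objectwise functor $C_*:\cat{X}\to\cat{X}_{\cat{A}}$ is symmetric monoidal and preserves colimits.

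\begin{cons}
For a continuous semialgebraic map $Z\to S$, let $Y(Z/S)$ send $k$ to $N(Z\times_S\dots\times_SZ)$, where the $k$-fold fiber product is stratified by the coincidences among its coordinates. We omit $S$ when it is a point. This is functorial, and continuously so, in fiberwise injective maps. It is symmetric monoidal by \ref{strat}(1).

In particular $V\mapsto Y(V)$ is a symmetric monoidal functor $\V\to\cat{X}$. For a space $X$ with a map to $\V$, that is, with a vector bundle $V$, we put
\[Y[X]=\colim_{x\in X}Y(V_x).\]
This object has base $X$ and fibers $Y(V_x)$. The functor $Y[-]$ is symmetric monoidal and preserves colimits.
\end{cons}

\subsection{Cones}

For compact $Z$, let $cZ=Z\times[0,\infty)/Z\times 0$.

\begin{prop}\label{cone}
There is a colimit-preserving endofunctor $\on{Cone}$ of $\cat{X}_{\cat{A}}$ with a natural map $F\boxtimes C_*Y(\R)\to\on{Cone}(F)$, and there are equivalences
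\[\on{Cone}\big(C_*Y(S\times Z/S)\big)\simeq C_*Y(S\times cZ/S)\]
for compact $Z$, natural in fiberwise homeomorphisms. Under these, the natural map is induced by $Z\times\R\cong Z\times(0,\infty)\subset cZ$.
\end{prop}

\begin{proof}
The cone is the colimit of the diagram $Z\times[0,\infty)\leftarrow Z\to *$, indexed by $J=(1\leftarrow2\to3)$. For $\epsilon\in J^k$, put $I=\epsilon^{-1}\{1,2\}$ and $I'=\epsilon^{-1}(1)$. We have a proper map
\[\pi_\epsilon:S\times Z^I\times[0,\infty)^{I'}\to S\times(cZ)^k.\]
Stratify $Z^I$ by coincidences, and $[0,\infty)^{I'}$ by the equations $t_i=t_j$ and $t_i=0$. Set $t_i=0$ for $i\notin I'$. The $i$-th and $j$-th points of the cone agree exactly when $t_i=t_j=0$, or when $t_i=t_j>0$ and $z_i=z_j$. This rule is a map from the product of the two posets of strata to $P_k$, and it does not depend on $Z$. Use it to define
\[\on{Cone}(F)(k)=\Lambda\colim_{\epsilon\in J^k}F(I)\times C_*N([0,\infty)^{I'}).\]
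This is contravariant in $k$ by precomposition of $\epsilon$. The constant $\epsilon=1$, restricted to $(0,\infty)^k$, gives the natural map.

The fibers of the $\pi_\epsilon$ over a point form a product of diagrams $*\leftarrow\varnothing\to\varnothing$ and $Z\leftarrow Z\to*$. Its colimit is contractible, so $\F_p\simeq\lim_\epsilon R\pi_{\epsilon*}\F_p$. By proper base change, $T$ commutes with $R\pi_{\epsilon*}$. The two parts of \ref{strat} now show that the maps $\pi_\epsilon$ induce the required equivalence.
\end{proof}

\subsection{Families of operads}

Assume $d\geq3$. An operad is \emph{reduced} if its spaces of nullary and unary operations are contractible.

\begin{prop}\label{tooperads}
There is a map $B\Aut(LY(\R^d))\to B\Aut(L\E_d)$ under $BO(d)$.
\end{prop}

\begin{proof}
Let $V$ have dimension $d$. The Segal space $Y(V)(k)$ is the exit path category of $V^k$. Form the category of pairs $(k,x\in V^k)$, in which a morphism $(k,x)\to(l,y)$ is a map $f:k\to l$ with an exit path from $y\circ f$ to $x$. Its full subcategory on injective $x$ is the configuration category $\on{con}(V)$ of \cite{BW}. The spaces in its nerve are iterated pullbacks of values of $Y(V)$. All of these spaces are products of configuration spaces of $V$ up to equivalence, so they are simply connected and of finite type. Hence $L$ preserves the pullbacks in question, as well as the Segal condition. The same construction therefore turns $LY(V)$ into $L\on{con}(V)$.

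Boavida de Brito and Weiss define a restriction functor $j^*$ from operads to simplicial spaces over the nerve of $\cat{Fin}$. The values of $j^*\mathscr{Q}$ are products of spaces of operations of $\mathscr{Q}$. They show that $j^*\E_V\simeq\on{con}(V)$ naturally in $V$, and that
\[\Map(\E_V,\mathscr{Q})\simeq\Map(\on{con}(V),j^*\mathscr{Q})\]
for reduced $\mathscr{Q}$ (\cite[\S7]{BW}, see also \cite[\S1]{BH}). Taking $\mathscr{Q}=L\E_V$ gives $\Aut(L\E_V)\simeq\Aut(L\on{con}(V))$.
\end{proof}

We need to keep track of orientations, which completion at an odd prime would destroy. Let $\cat{G}\simeq\Z\times BO(1)$ be the symmetric monoidal groupoid of graded real lines, and $\det:\V\to\cat{G}$ the determinant. For $X$ over $\V$, we pass to fibers over $\cat{G}$ and regard $X$ and $Y[X]$ as functors on $\cat{G}$. Products become Day convolutions. From now on, $C_*X$ and $C_*Y[X]$ are formed objectwise on $\cat{G}$. Thus $C_*X$ means the chains of the orientation cover $X^+$, with its involution.

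We write $\widehat{X}$ for the total space of $UC_*X$ over $\cat{G}$. If $X^+$ is tame, then $\widehat{X}=(LX^+)_{hC_2}$. Let $\mathcal{G}_p\subset\Aut(L\E_d)$ be the union of the two components which meet $O(d)$.

\begin{prop}\label{family}
The map $BO(d)\to B\mathcal{G}_p$ extends to $\phi:\widehat{BO}(d)\to B\mathcal{G}_p$, with the following property. Let $v:X\to BO(d)$ be a map with $X^+$ tame. Let $\alpha$ be an automorphism of $C_*Y[X]$ which restricts to the identity over some point of $X$, and let $a$ be the induced automorphism of $\widehat{X}$. Then $\phi\hat{v}a\simeq\phi\hat{v}$.
\end{prop}

\begin{proof}
Each value of $Y[X^+]$ fibers over $X^+$ with simply connected finite fiber, and the monodromy on homology is trivial. So it is tame. By the fiber lemma \cite[II.5.1]{BK}, applying $UC_*$ produces a family over $LX^+$ with fiber $LY(\R^d)$. It is pulled back from the corresponding family over $LBSO(d)$, compatibly with the involutions. The latter family and \ref{tooperads} define $\phi$.

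Now $U\alpha$ is an automorphism of the family over $\widehat{X}$ which covers $a$. This is a homotopy between the two maps to $B\Aut(L\E_d)$. It is constant at one point, so it lifts to the covering space $B\mathcal{G}_p$.
\end{proof}

\section{The Galois action}

In this section, we construct a monoid over $\V$ on whose configuration object the Galois group acts.

\subsection{Varieties}

\begin{prop}\label{galois}
Consider the functor sending a morphism $Z\to S$ of $\Q$-varieties to $C_*Y(Z(\C)/S(\C))$. Each $\sigma\in\Aut(\C)$ induces a symmetric monoidal automorphism of this functor.
\end{prop}

\begin{proof}
Let $Z$ be a $\Q$-variety stratified by subvarieties. The cosimplicial algebra $R\Gamma(Z_\C,T^{\bullet+1}\F_p)$ can be formed in the étale topology, and $\sigma$ acts on it naturally in $Z$. Direct images preserve constructible complexes and commute with passage to the analytic topology \cite[XVI, 4.1 and 5.1]{SGA}. By \ref{strat}(2), this algebra is therefore $C^*(N(Z(\C))_\bullet;\F_p)$.

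These cochains are finite. Dualizing and extending scalars, we get a natural automorphism of $C_*N(Z(\C))$ over $NP$. It is monoidal, because this functor preserves finite products. The functor $Y$ and its monoidal structure are obtained by applying $N$ to fiber powers and to refinement maps, and these are defined over $\Q$.
\end{proof}

Put $q=3$ if $p=2$. If $p$ is odd, let $q$ be an odd positive integer which topologically generates $\Z_p^\times$. The cyclotomic character is onto, so we may fix $\sigma$ acting by $q$ on $\pi_2LBGL_1(\C)\cong\Z_p$.

\subsection{A monoid of vector spaces}

\begin{cons}
Write $\on{Free}$ for the free commutative monoid functor. Let $\Nn$ be the pushout of commutative monoids
\[\V_\C\times\V\longleftarrow\on{Free}(BU(1))\longrightarrow\on{Free}(BSO(3)),\]
where a complex line $\ell$ is sent to $(\ell,\R)$ on the left and to $\ell\oplus\R$ on the right. Taking underlying real vector spaces defines $v:\Nn\to\V$. The monoid $\pi_0\Nn$ is free on $x=\C\in\V_\C$ and $y=\R\in\V$. We write $\Nn_{n,m}$ for the component of $x^ny^m$, on which $v$ has rank $2n+m$. We grade by $n$ as well as by $\cat{G}$.
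\end{cons}

Let $\lambda$ be the tautological bundle on $BSO(3)$, and let $\cat{c}=C_*Y(\C)$.

\begin{prop}\label{action}
There is an automorphism $\sigma$ of the graded commutative algebra $C_*Y[\Nn]$ and an automorphism $s$ of $\cat{c}$ such that
\begin{enumerate}
\item $\sigma$ restricts to the identity on the algebra $C_*Y[\V]$;
\item the map $\cat{c}\to C_*Y[\Nn]$ given by $x$ intertwines $s$ and $\sigma$;
\item the map of commutative monoids $v'=\hat{v}\sigma:\Nn\to\widehat{\V}$ restricts on $BSO(3)$ to a map with stable class $\psi^q(\lambda-3)$.
\end{enumerate}
\end{prop}

\begin{proof}
Consider the category of pairs $(S,n)$, with $S$ a $\Q$-variety, whose morphisms are the maps of trivial bundles $S\times\A^n\to S'\times\A^n$ that are linear isomorphisms on fibers. It is symmetric monoidal under exterior sum. For each $n$, the bar construction of $GL_n$ is cofinal in it. Hence the colimit of the symmetric monoidal functor $(S,n)\mapsto Y(S\times\A^n/S)$ is the commutative algebra $Y[\V_\C]$. By \ref{galois}, $\sigma$ acts on its chains. We let $s$ be the action of $\sigma$ on the chains of $Y(\A^1)$.

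Bar constructions and \ref{galois} also make $\sigma$ act on the chains of the map
\[Y(\A^1)_{hGL_1}\to Y(\PP^1)_{hPGL_2}.\]
Apply \ref{cone}. The cone $c\PP^1(\C)$, with the action of the maximal compact subgroup $SO(3)\subset PGL_2(\C)$, is $\R^3$ with its linear action. The embedding $\C\times\R\to c\PP^1(\C)$ is $U(1)$-equivariantly isotopic to its derivative at a fixed point. So $\sigma$ acts on the map
\[C_*Y[BU(1)]\boxtimes C_*Y(\R)\to C_*Y[BSO(3)]\]
induced by $\ell\mapsto\ell\oplus\R$, and it acts trivially on the factor $C_*Y(\R)$.

The bundles on $\V_\C$ and $BSO(3)$ are canonically oriented, so these actions induce graded actions. Let $\sigma$ act trivially on $C_*Y[\V]$. Since $C_*Y[-]$ preserves free commutative algebras and their pushouts, we obtain the automorphism $\sigma$, with (1) and (2).

By the Atiyah--Segal theorem \cite{AS}, $KO(BSO(3);\Z_p)=\Z_p[[\lambda-3]]$, and this ring injects into $K(BU(1);\Z_p)$. It suffices to check (3) on $BU(1)$, where $\sigma$ sends the line bundle $\ell$ to $\ell^q$.
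\end{proof}

\section{The operad of a vector bundle at one prime}

The automorphism $\sigma$ has degree $q^n$ on the spheres over $\Nn_{n,m}$. In this section, we correct this degree, glue together the components of a given rank, and deduce the $p$-adic form of our first result.

\subsection{Stability}

\begin{prop}\label{stability}
The graded complex $C=C_*\Nn$ is of finite type in each bidegree $(n,m)$. In this bidegree, the cofibers $C/x$, $C/y$ and $C/(x,y)$ of multiplication by $x$ and $y$ are respectively $2n$-connective, $m$-connective and $(2n+m)$-connective.
\end{prop}

\begin{proof}
Let $D$ be the cofiber of $C_*BU(1)\to C_*BSO(3)$, placed in bidegree $(1,1)$. Since $BU(1)$ is the sphere bundle of $\lambda$, it is the complex of a Thom space of rank $3$ and is $3$-connective. Filter the pushout defining $C$ by putting $C_*BSO(3)$ in filtration $1$ and everything else in filtration $0$. This filtration is finite in each bidegree, and its associated graded is
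\[C_*\V_\C\otimes C_*\V\otimes\on{Sym}(D).\]
Here $C_*\V_\C/x$ and $C_*\V/y$ consist of the Thom spaces over $BU(n)$ and $BO(m)^+$, which are $2n$-connective and $m$-connective. The term $\on{Sym}^i(D)$ lies in bidegree $(i,i)$ and is $3i$-connective. The three estimates follow.
\end{proof}

\begin{cons}
For $r\geq1$, let $\M_r$ be the colimit of the finite zigzag of right multiplications
\[\Nn_{0,r}\xleftarrow{y^2}\Nn_{0,r-2}\xrightarrow{x}\Nn_{1,r-2}\xleftarrow{y^2}\Nn_{1,r-4}\xrightarrow{x}\Nn_{2,r-4}\longleftarrow\cdots\]
which ends at $\Nn_{\lfloor r/2\rfloor,r-2\lfloor r/2\rfloor}$. The identification $\C=\R^2$ gives a map $v:\M_r\to BO(r)$. Left multiplication by $y$ gives a map $\M_r\to\M_{r+1}$ over $BO(r)\to BO(r+1)$.
\end{cons}

\begin{prop}\label{connected}
The space $\M_r^+$ is tame, and $\widehat{\M}_r\to\widehat{\M}_{r+1}$ is $r$-connected.
\end{prop}

\begin{proof}
Filter $\M_r$ by initial segments of the zigzag. The first stage is $\Nn_{0,r}=BO(r)$. The $n$-th quotient has chains $C/x$ in bidegree $(n,r-2n)$, which is $2$-connective for $n\geq1$. So $\M_r^+$ is tame.

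The cofiber of $C_*\M_r\to C_*\M_{r+1}$ is filtered with quotients $C/(x,y)$ in bidegrees $(n,r+1-2n)$. It is therefore $(r+1)$-connective. We conclude by the Whitehead theorem for simply connected $p$-complete spaces.
\end{proof}

\subsection{Correcting the degree}

The automorphism $\sigma$ of $C_*\Nn$ fixes $x$ and $y$. It thus induces automorphisms $a$ of the spaces $\widehat{\M}_r$. They commute with the maps $\widehat{\M}_r\to\widehat{\M}_{r+1}$ and restrict to $\sigma$ on each $\widehat{\Nn}_{n,m}$.

\begin{prop}\label{correction}
The maps $\phi(\hat{v}\oplus\R^2)$ and $\phi(\hat{v}a\oplus\R^2)$ from $\widehat{\M}_r$ to $B\mathcal{G}_p$, for $d=r+2$, are homotopic.
\end{prop}

\begin{proof}
Write $\cat{N}_{n,m}=C_*Y[\Nn_{n,m}]$. The chains on the configuration object of the bundle $v\oplus\R^2$ over $\M_r$ are the colimit of a zigzag made of the spans
\[\cat{N}_{n,m}\boxtimes\cat{c}\xleftarrow{y^2}\cat{N}_{n,m-2}\boxtimes\cat{c}\boxtimes\cat{c}\xrightarrow{x}\cat{N}_{n+1,m-2}\boxtimes\cat{c}.\]
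On $\cat{N}_{n,m}\boxtimes\cat{c}$, take the automorphism $\sigma\boxtimes s^{-n}$. By \ref{action}, the left arrow is compatible with $\sigma\boxtimes1\boxtimes s^{-n}$ on the middle term, and the right arrow with $\sigma\boxtimes s\boxtimes s^{-n-1}$.

The exchange of the two factors of $\cat{c}\boxtimes\cat{c}=C_*Y(\R^4)$ is induced by an element of $SO(4)$, so it is homotopic to the identity. Hence $s\boxtimes1\simeq1\boxtimes s$, and the two automorphisms of the middle term are homotopic. A zigzag has no composable arrows, so no further coherence is needed. We obtain an automorphism $\alpha$ of the colimit.

It is the identity over $\Nn_{0,r}$. It induces $a$ on the base, because the bases of $\cat{c}$ and $\cat{c}\boxtimes\cat{c}$ are terminal. Now apply \ref{family}.
\end{proof}

\subsection{The $p$-adic theorem}

We use two classical facts about a connected finite complex $B$. First, a stably fiber homotopy trivial class in $\widetilde{KO}(B)$ lies in the image of $\psi^q-1$ on $\widetilde{KO}(B)\otimes\Z_p$. This is the $p$-adic form of Adams's theorem $J'=J''$ \cite{Ada}. Second, let $\xi$ be the tautological bundle on $BO(2)$. Every class in $\widetilde{KO}(B)$ is the pullback of $\xi-2$ along a stable map $B\to BO(2)$, by Becker's theorem \cite{Bec}.

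\begin{theo}\label{padic}
Let $d\geq3$, and let $V$ and $V'$ be stably fiber homotopy equivalent bundles of rank $d$ over a finite complex $B$ of dimension at most $d-2$. Then the two associated maps $B\to B\mathcal{G}_p$ are homotopic.
\end{theo}

\begin{proof}
We may assume that $B$ is connected. Put $r=d-2$.

(1) Under $O(2)\subset SO(3)$, the bundle $\lambda$ restricts to $\xi\oplus\det\xi$. As $q$ is odd, $\psi^q$ fixes $\det\xi$. Recall also that $\psi^q$ is a stable operation after $p$-completion. The two facts above therefore give a $p$-adic stable map $w:B\to BSO(3)$ such that
\[V'-V=(\psi^q-1)\,w^*(\lambda-3)\quad\text{in }\widetilde{KO}(B)\otimes\Z_p.\]
Since $w_1V=w_1V'$, this equation also holds in $[B,\widehat{BO}]$.

(2) Let $\Nn_\infty$ be the identity component of the group completion of $\Nn$. The corresponding spectrum is obtained from $ku\oplus ko$ by attaching cells of dimension at least $3$. So $\Nn_\infty^+$ is simply connected. The maps $v$ and $v'$ extend to infinite loop maps $\Nn_\infty\to\widehat{BO}$. By \ref{action}, their restrictions along
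\[\Omega^\infty\Sigma^\infty BSO(3)\times BO\to\Nn_\infty\]
are $(w,W)\mapsto w^*(\lambda-3)+W$ and $(w,W)\mapsto\psi^qw^*(\lambda-3)+W$. Complete over $BO(1)$, and take $w$ as in (1) and $W=V-w^*(\lambda-3)$. We get a map $z:B\to\widehat{\Nn}_\infty$ on which $v$ and $v'$ have the stable classes of $V$ and $V'$.

(3) Apply \ref{stability} and the group completion theorem with local coefficients \cite{RW}. For large $n$ and $m$, they show that $\Nn^+_{n,m}$ is tame and that $\widehat{\Nn}_{n,m}\to\widehat{\Nn}_\infty$ is $r$-connected. Lift $z$ to $\widehat{\Nn}_{n,m}$ and send it to $\widehat{\M}_{2n+m}$. By \ref{connected}, lift it further to $z':B\to\widehat{\M}_r$. Then $\hat{v}z'$ and $\hat{v}az'$ have the stable classes of $V$ and $V'$.

The map $\widehat{BO}(d)\to\widehat{BO}$ is $d$-connected and $\dim B<d$. So $\hat{v}z'\oplus\R^2$ is homotopic to $V$ as a map to $\widehat{BO}(d)$, and $\hat{v}az'\oplus\R^2$ is homotopic to $V'$. The theorem follows from \ref{correction}.
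\end{proof}

\section{The integral theorem}

In this section, we glue the $p$-adic equivalences. Since $\E_d$ has operations in all arities, this does not follow from the Hasse principle for spaces of finite type.

\subsection{Rational automorphisms}

For a simply connected space $X$, write $X_\Q$ for its rationalization, $X_\wedge$ for the product of its $p$-completions, and $X_\A=(X_\wedge)_\Q$, where now $\A=\widehat{\Z}\otimes\Q$. For $t\in\{\Q,\wedge,\A\}$, let $\Hh_t$ be the component of the natural map in $\Map(\E_d,(\E_d)_t)$. A reflection $\rho$ of $\R^d$ acts on $\Hh_t$ by conjugation.

\begin{prop}\label{rational}
Let $d\geq4$ and $t\in\{\Q,\A\}$. Then $\Hh_t$ is a simple rational space, $\rho$ acts by $-1$ on $\pi_j\Hh_t$ for $1\leq j\leq d$, and $\pi_{d-2}\Hh_t=0$.
\end{prop}

\begin{proof}
Fresse and Willwacher \cite{FW} identify $\Aut((\E_d)_\Q)$ with the semidirect product of $\Q^\times$ and the exponential group of the graph complex $\on{GC}^2_d$. Thus $\pi_j\Hh_\Q=H_j(\on{GC}_d^2)$ for $j\geq1$, and $\mu\in\Q^\times$ acts by $\mu^g$ in loop order $g$. A connected graph with $e$ edges has degree $dg-e$.

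In loop order $1$, the homology is spanned by the cycles of length $e\equiv2d+1$ modulo $4$. In loop order $g\geq2$, it is computed by graphs with at least trivalent vertices \cite[\S3]{Wil}. Such graphs have $e\leq3g-3$, so their degree is at least $2d-3>d$. Hence only loop order $1$ occurs in degrees at most $d$, and nothing occurs in degree $d-2$.

The reflection has order $2$ in $\pi_0$, and the kernel of the projection to $\Q^\times$ is torsion free. So $\rho$ projects to $-1$. That kernel acts trivially on the associated graded for loop order. This proves the case $t=\Q$.

For $t=\A$, use the tower of mapping spaces truncated in arity $k$, whose limit is the full mapping space. Each stage is a pullback of the previous one and of spaces of equivariant maps out of finite free $\Sigma_k$-complexes \cite{GW}, \cite[\S7]{KK1}. It is thus built by finitely many pullbacks from the spaces of operations of the target. Localization of nilpotent spaces, and completion of nilpotent spaces of finite type, preserve the components of pullbacks \cite{MP}.

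It follows that the component $\Hh^k_t$ of the $k$-th stage is obtained by applying $(-)_t$ to the identity component for the target $\E_d$, which is an $H$-space of finite type. So $\pi_j\Hh^k_\Q$ is finite dimensional and $\pi_j\Hh^k_\A=\pi_j\Hh^k_\Q\otimes\A$. Both towers are Mittag-Leffler, and $\pi_j\Hh_t=\lim_k\pi_j\Hh_t^k$. In particular $\Hh_\A$ is simple and rational. A tower of finite dimensional vector spaces with zero limit is pro-zero, and remains so after tensoring with $\A$. Applying this to $\pi_{d-2}$, and to the $\rho$-invariants of $\pi_j$ for $j\leq d$, finishes the proof.
\end{proof}

\subsection{Gluing}

\begin{theo}\label{integral}
Let $V$ and $V'$ be vector bundles of rank $d$ over a finite complex $B$ of dimension at most $d-2$. The families of operads $\E_V$ and $\E_{V'}$ are equivalent if and only if $V$ and $V'$ are stably fiber homotopy equivalent.
\end{theo}

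\begin{proof}
The condition is necessary, because $\E_V(2)$ is the sphere bundle of $V$ up to fiber homotopy. For the converse, assume that $B$ is connected. If $d\leq3$, the bundles are determined by $w_1$, so assume $d\geq4$.

Write $V=V_0\oplus\R$ and $V'=V_0'\oplus\R$, and choose an isomorphism $\delta:\det V\cong\det V'$. Let $\Hh_t(B)\to B$ be the fibration whose fiber at $b$ is the component of $\Map(\E_{V_b},(\E_{V'_b})_t)$ containing the isometries compatible with $\delta$. Conjugation by the reflection $\rho$ in the last coordinate is a fiberwise involution, and each fiber is $\Hh_t$ with its involution.

(1) By \ref{rational}, the space $\Hh_\Q^{hC_2}$ is $d$-connected. So $\Hh_\Q(B)$ has a section $h_\Q$ which is homotopy fixed.

(2) Let $B'$ be the $(d-3)$-skeleton of $B$, and let $B''=B\cup_{B'}(B'\times S^1)$. This complex has dimension at most $d-2$, and it projects to $B$ and to $S^1$. Let $\mu$ be the pullback of the Möbius line bundle. Apply \ref{padic}, at every prime, to the bundles $V_0\oplus\mu$ and $V'_0\oplus\mu$ on $B''$. After composing with $\rho$ if necessary, each of the resulting equivalences is compatible with $\delta$ over $B$. Together they give a section $h$ of $\Hh_\wedge(B)$. The part over $B'\times S^1$ says that $\rho$ fixes the homotopy class of $h|_{B'}$.

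(3) We claim that $h$ and $h_\Q$ have homotopic images in $\Hh_\A(B)$. Suppose that they are homotopic over the $(j-1)$-skeleton, with $j\geq1$. The homotopy classes of sections over the $j$-skeleton which extend this class form a quotient of the cochain group $C^j(B;\pi_j\Hh_\A)$, with origin $h_\Q$. The quotient is taken by the image of the fundamental group of the space of sections over the $(j-1)$-skeleton. That group is divisible, so the quotient is a rational vector space. By \ref{rational}, $\rho$ acts on it by $-1$. If $j\leq d-3$, the class of $h$ is fixed by $\rho$, and so it is zero. If $j=d-2$, the vector space is zero. This proves the claim.

(4) The arithmetic square expresses $\E_{V'}$ as the fiberwise pullback of $(\E_{V'})_\wedge$ and $(\E_{V'})_\Q$ over $(\E_{V'})_\A$. So $h$, $h_\Q$ and the homotopy of (3) define a fiberwise map $\E_V\to\E_{V'}$. In each arity it is a map of simply connected spaces of finite type which is an equivalence at every prime. Hence it is an equivalence.
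\end{proof}

\section{The field theory}

In this section, we apply \ref{integral} to the universal bundle with a fiber homotopy trivialization.

\subsection{The cobordism category}

For a unital operad $\mathscr{O}$, let $\cat{Mor}(\mathscr{O})$ be the symmetric monoidal category of algebras and bimodules in unital right $\mathscr{O}$-modules. For $\theta:B\to BO(d)$, let $\E_d^\theta$ be the colimit over $B$ of the corresponding family of operads. Let $\cat{Cob}_d^\theta$ be the category of $d$-dimensional bordisms with a lift of the tangent bundle along $\theta$. As in \cite{Hor}, objects and bordisms need not be compact.

Krannich and Kupers provide a symmetric monoidal functor
\[\cat{Cob}_d^\theta\to\cat{Mor}(\E_d^\theta),\]
natural in $\theta$, which sends a manifold to its module of embeddings of disks. More precisely, they construct it for $B=BO(d)$ in \cite{KK1}. They show in \cite[Theorem A]{KK2} that $\cat{Mor}$ is functorial by left Kan extension, and that the target for general $\theta$ is the pullback of the target for $BO(d)$ along the functor between cospans of spaces over $B$ and over $BO(d)$. The source is the same pullback by definition. When $B$ is a point, we get the framed category $f\cat{Cob}_d$, and the functor assigns to manifolds the algebras and bimodules of \cite[\S\S4, 6]{Hor}.

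Let $A$ be an $\E_d$-algebra in a presentably symmetric monoidal category $\cat{C}$. An algebra $P$ in right $\E_d$-modules determines the category $P\cat{Mod}_A$ of modules over $P\otimes_{\E_d}A$. The functor $-\otimes_{\E_d}A$ is symmetric monoidal and preserves colimits. So $P\mapsto P\cat{Mod}_A$ is a symmetric monoidal functor
\begin{equation}\label{modules}
\cat{Mor}(\E_d)\to\cat{Mod}_{\cat{C}}(\cat{Pr}^L).
\end{equation}
This is the $\infty$-categorical form of \cite[\S3]{Hor}; see \cite[4.8.5]{HA}. Horel's field theory is its restriction to the bimodules of framed bordisms.

\begin{defi}
Give $G/O$ a cell structure with finite skeleta, and let $B_d$ be its $(d-2)$-skeleton. We write $\theta_d:B_d\to BO(d)$ for the pointed lift of $B_d\to BO$.
\end{defi}

\begin{theo}\label{main}
The functor $f\cat{Cob}_d\to\cat{Mor}(\E_d)$ extends to a symmetric monoidal functor
\[\cat{Cob}_d^{\theta_d}\to\cat{Mor}(\E_d).\]
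Consequently, for every $\E_d$-algebra $A$ in every presentably symmetric monoidal category $\cat{C}$, Horel's field theory extends to a symmetric monoidal functor $\cat{Cob}_d^{\theta_d}\to\cat{Mod}_{\cat{C}}(\cat{Pr}^L)$, naturally in $A$.
\end{theo}

\begin{proof}
The bundle on $B_d$ is stably fiber homotopy trivial. By \ref{integral}, its family of little disks operads is constant. After composing with an automorphism of $\E_d$, we may take the trivialization to be the identity at the base point. It defines a retraction $\E_d^{\theta_d}\to\E_d$ of the inclusion $\E_d\to\E_d^{\theta_d}$. The required functor is the composite
\[\cat{Cob}_d^{\theta_d}\to\cat{Mor}(\E_d^{\theta_d})\to\cat{Mor}(\E_d).\]
By naturality in $\theta$, it restricts to the given functor on framed bordisms. Composing with \eqref{modules} gives the second statement.
\end{proof}

As in Horel's formulation, the action factors through the operad whose spaces of operations are the components of the spaces of bimodules which are represented by bordisms.

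\subsection{Necessity of the hypothesis}

A locally constant factorization algebra on $W$ is the same as a family of $\E_{T_wW}$-algebras indexed by $w\in W$ \cite[5.4.5]{HA}. We say that $A$ \emph{can be placed on $W$} if there is such a family whose members are all equivalent to $A$, under some framing of $T_wW$.

\begin{prop}\label{optimal}
Let $W$ be a $d$-manifold with the homotopy type of a complex of dimension at most $d-2$. The following are equivalent.
\begin{enumerate}
\item The bundle $TW$ is stably fiber homotopy trivial.
\item The manifold $W$ has a $\theta_d$-structure.
\item Every $\E_d$-algebra, in every presentably symmetric monoidal category, can be placed on $W$.
\end{enumerate}
The implications from (2) to (3) and from (3) to (1) hold for every $d$-manifold.
\end{prop}

\begin{proof}
Under (1), the stable tangent bundle lifts to $G/O$, and the lift compresses into $B_d$. Bundles of rank $d$ on $W$ are determined by their stable classes, which gives (2). Under (2), the family $\E_{TW}$ is constant by \ref{integral}, which gives (3).

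Assume (3), and take for $A$ the operad $\E_d$ itself, as an algebra in right $\E_d$-modules. By the Yoneda lemma, its endomorphism operad is $\E_d$. In particular its underlying object has a contractible space of automorphisms, so the family of underlying objects over $W$ is constant. The algebra structures are then a family of maps $\E_{T_wW}\to\E_d$, each of which is an equivalence. In arity $2$ they trivialize the sphere bundle of $TW$.
\end{proof}

\begin{exa}
Let $K$ be the K3 surface. It is almost parallelizable, so its tangent bundle is stably fiber homotopy trivial, while $p_1(K)\neq0$. The rank $6$ bundle $TK\oplus\R^2$ is thus pulled back from $B_6$. Hence every $\E_6$-algebra can be integrated over $K\times\R^2$ and over the closed manifold $K\times S^1\times S^1$. Neither manifold is stably parallelizable.
\end{exa}

\subsection{Adding two dimensions}

For an algebra with two more directions of commutativity, no restriction on the homotopy dimension remains. Let $\theta'_d$ be the pullback of $\theta_{d+2}$ along $BO(d)\to BO(d+2)$.

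\begin{coro}\label{change}
Every $\E_{d+2}$-algebra in $\cat{C}$ determines a symmetric monoidal functor
\[\cat{Cob}_d^{\theta'_d}\to\cat{Mod}_{\cat{C}}(\cat{Pr}^L)\]
which extends the framed theory of its underlying $\E_d$-algebra. Every stable fiber homotopy trivialization of the tangent bundle of a $d$-dimensional bordism comes from a $\theta'_d$-structure. This structure can be chosen to extend a given compatible one on the boundary.
\end{coro}

\begin{proof}
Take products with $\R^2$ and apply \ref{main}. The remaining assertions follow by obstruction theory, since $B_{d+2}\to BO(d+2)\times_{BO}G/O$ is $d$-connected.
\end{proof}

\begin{coro}
Let $M$ and $M'$ be homotopy equivalent closed manifolds of the same dimension. The categories of locally constant factorization algebras on $M\times\R^2$ and on $M'\times\R^2$, with values in any presentably symmetric monoidal category, are equivalent.
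\end{coro}

\begin{proof}
A homotopy equivalence preserves the stable fiber homotopy type of the tangent bundle \cite{Ati}. By \ref{integral}, it therefore identifies the families $\E_{TM\oplus\R^2}$ and $\E_{TM'\oplus\R^2}$.
\end{proof}

\end{document}
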